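\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage{amssymb,enumitem,hyperref}
\usepackage[margin=2.7cm]{geometry}
\setlist[enumerate]{label=\normalfont(\roman*),leftmargin=2.4pc}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\KK}{\mathsf{K}}
\newcommand{\LL}{\mathsf{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\conv}{\operatorname{conv}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
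\begin{document}
\title[Fundamental groups of $\eps$-lc Fano varieties]{An asymptotically sharp bound on the fundamental group of the smooth locus of a Fano variety}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We determine how large the fundamental group of the smooth locus of a $d$-dimensional $\eps$-log canonical Fano variety can be as $\eps$ tends to zero. For every $d\ge3$ the maximum order is $(18+o(1))\,\eps^{-2^{d-1}}$. The varieties need not be toric, and their Picard rank and Gorenstein index are arbitrary.
\end{abstract}
\maketitle

\section{Introduction}
A \emph{Fano variety} $X$ is a normal complex projective variety with klt singularities such that $-K_X$ is ample. It is \emph{$\eps$-lc} if every prime divisor over $X$ has log discrepancy at least $\eps$. The fundamental group $G=\pi_1(X_\reg)$ of the smooth locus is finite~\cite{Bra21}, so $X=Y/G$ for a Fano variety $Y$ on which $G$ acts freely in codimension one. By~\cite{Bir21} the order of $G$ has a maximum $M_d(\eps)$ as $X$ ranges over the $\eps$-lc Fano varieties of dimension $d$. We find the growth of this maximum, including the leading constant:

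\begin{theorem}\label{main}
\leavevmode
\begin{enumerate}
\item If $d=2$ then, for all sufficiently small $\eps$,
\[
M_2(\eps)\le 18\,\eps^{-2}.
\]
\item If $d\ge3$ then, as $\eps\to0$,
\[
M_d(\eps)=(18+o(1))\,\eps^{-2^{d-1}}.
\]
Moreover, $M_d(1/q)\ge18(u_{d-1}-1)^2$ for every integer $q\ge3$.
\end{enumerate}
\end{theorem}

Here $u_1:=q$ and $u_{i+1}:=u_i(u_i+1)$, so that $u_i$ is a monic polynomial in $q$ of degree $2^{i-1}$. The varieties giving the lower bound are described in Proposition~\ref{example}. The upper bound is a special case of Theorem~\ref{triples}, which is proved in~\S\ref{sec:proof}.

\section{Background}
\subsection{Log discrepancies}\label{subsec:disc}
We follow the terminology of~\cite{KM98}. A projective variety $Y$ is of \emph{Fano type} if there is a $\Q$-divisor $\Gamma\ge0$ with $(Y,\Gamma)$ klt and $-(K_Y+\Gamma)$ ample. This property is preserved by contractions and by birational contractions~\cite[Lemma~2.8]{PS09}. We use the minimal model program (MMP) of~\cite{BCHM10}, also in its equivariant form~\cite{Pro21}.

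Let $\LL$ be a function field of dimension $d$ over $\C$. By a \emph{valuation} of $\LL$ we mean $v=c\ord_E$, where $E$ is a prime divisor on a normal model and $c\in\Q_{>0}$. For a nonzero rational $\ell$-canonical form $\Omega$ set
\[
a_\Omega(v):=c\left(1+\tfrac1\ell\ord_E\Omega\right).
\]
Then $a_{\varphi\Omega}(v)=a_\Omega(v)+v(\varphi)/\ell$, and $a_\Omega(v)$ does not change when $v$ is extended to a finite extension of $\LL$. If $K_Y+B\sim_\Q0$ and $\Div\Omega=-\ell B$, then $a_B:=a_\Omega$ is the log discrepancy function of $(Y,B)$.

Let $f_1,\ldots,f_d\in\LL$ be algebraically independent and $\omega=\dlog f_1\wedge\cdots\wedge\dlog f_d$. Then $a_\omega(v)\ge0$, with equality if and only if the initial forms of the $f_i$ in the graded ring $\operatorname{gr}_v\LL$ are algebraically independent. Indeed, after a monomial substitution $f_2,\ldots,f_d$ are units along $E$. The form $\omega$ then has at most a simple pole, with residue $\ord_E(f_1)\,\dlog f_2|_E\wedge\cdots\wedge\dlog f_d|_E$.

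\subsection{Known bounds}
A Fano simplex $P$ with vertices in a lattice $N$ defines a fake weighted projective space $X$. In this case $\pi_1(X_\reg)$ is the quotient of $N$ by the span of the vertices~\cite{Buc08}, and $X$ is $\eps$-lc if and only if the origin is the only interior lattice point of $\eps P$. For $\eps=1$ the maximum order is known. Write $s_i=2,3,7,43,\ldots$ for the Sylvester numbers, that is, for the values of $u_i+1$ at $q=1$.

\begin{theorem}[{\cite[Theorem~1.1]{AKLN21}}]\label{akln}
If $X$ is a canonical fake weighted projective space of dimension $d\ge5$, then $|\pi_1(X_\reg)|\le3(s_{d-1}-1)^2$, and this bound is attained.
\end{theorem}

B\"auerle~\cite{Bau23} bounds the same group in terms of the Gorenstein index. Theorem~\ref{akln} rests on the product--sum inequalities of Averkov~\cite{Ave12} for barycentric coordinates, which Ambro~\cite{Amb16} extended to $1/q$-lc simplices. Outside the toric setting there are no such coordinates, and the closest result we know concerns the degree.

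\begin{theorem}[{\cite[Theorem~1.1]{BDY26}}]\label{bdy}
If $Y$ is an $\eps$-lc Fano variety of dimension $d\ge2$, then $(-K_Y)^d\le C_d\,\eps^{-(2^d-d-1)}$, and the exponent is optimal.
\end{theorem}

Since $|G|=(-K_Y)^d/(-K_X)^d$, one can bound $|G|$ by combining Theorem~\ref{bdy} with a lower bound for the degree. However, suitable cyclic quotients of $\P^d$ have degree of order $\eps^d$, so this cannot give an exponent smaller than $2^d-1$.

\subsection{The extremal examples}
We adapt the extremal simplex of Theorem~\ref{akln}, using the numbers $u_i$ of~\cite{Amb16}, and then divide by its symmetries.

\begin{proposition}\label{example}
Let $d\ge3$ and $q\ge3$. There is a $d$-dimensional $1/q$-lc Fano variety $X$ with $|\pi_1(X_\reg)|=18(u_{d-1}-1)^2$.
\end{proposition}

\begin{proof}
Put $m:=d-2$, $u:=u_{d-1}$ and $k:=u-1$. By induction,
\[
u=q\prod_{i=1}^m(u_i+1)\qquad\text{and}\qquad\sum_{i=1}^m\frac1{u_i+1}=\frac1q-\frac1u .
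\]
Let $T$ be the triangle with vertices $t_1=(2,-1)$, $t_2=(-1,2)$, $t_3=(-1,-1)$. Let $\mathbf 1=(1,\ldots,1)\in\Z^m$, and let $P$ be the simplex with vertices
\[
v_i=\bigl((u_i+1)e_i-q\mathbf 1,\,0\bigr)\quad(1\le i\le m),\qquad w_j=(-q\mathbf 1,\,kt_j)\quad(1\le j\le3)
\]
in $N=\Z^m\oplus\Z^2$. These are primitive, because $q$ divides every $u_i$. We have
\[
\tfrac1qP=\Bigl\{(x,y)\Bigm| x_i\ge-1,\ \lambda(x)\ge0,\ y\in\tfrac ku\lambda(x)T\Bigr\},\qquad\lambda(x):=1-\sum_{i=1}^m\frac{u}{u_i+1}x_i .
\]
An interior lattice point has $x_i\ge0$ and $\lambda(x)>0$. Hence $x=0$, and then $y=0$. So the fake weighted projective space $X_0$ defined by $P$ is $1/q$-lc. The $v_i$ have determinant $(u/q)(q/u)=1$ in $\Z^m$, so $\pi_1((X_0)_\reg)\cong\Z^2/\langle kt_1,kt_2\rangle$ has order $3k^2$.

The group $S_3$ acts linearly on $N$, fixing $\Z^m$ and permuting the $t_j$. We let it act on $X_0$ by composing each odd permutation with translation by the point $e_1\otimes(-1)$ of the torus. Then transpositions have no fixed points in the torus, and the fixed locus of a $3$-cycle in the torus has codimension two. If $\sigma\in S_3$ fixes pointwise the toric divisor over $X_0$ given by $n\in N$, then $\sigma$ fixes $n$ and acts trivially on $N/\Z n$. Thus $\sigma$ is unipotent of finite order, so $\sigma=1$. It follows that the action is free in codimension one, and $X:=X_0/S_3$ is Fano with $|\pi_1(X_\reg)|=18k^2$.

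Passing to the quotient divides the log discrepancy of a divisor by the order of its inertia group. This order is one for toric divisors. It is at most three for the others, whose log discrepancies over $X_0$ are at least one. Hence $X$ is $1/q$-lc.
\end{proof}

Taking $q=\lfloor1/\eps\rfloor$ gives the lower bound in Theorem~\ref{main}.

\subsection{Group actions on Calabi--Yau pairs}
For the upper bound we need a class that is closed under passing to the base of a fibration.

\begin{definition}
An \emph{$\eps$-triple} $(Y,B,G)$ consists of a variety $Y$ of Fano type, a finite group $G\subset\operatorname{Aut}Y$, and a $G$-invariant $\Q$-divisor $B\ge0$ with $K_Y+B\sim_\Q0$, such that $a_B(v)\ge\eps$ for every valuation $v$ of $\C(Y)$ that is integer-valued on $\C(Y)^G$. Let $g_d(\eps)$ be the supremum of $|G|$ over all $\eps$-triples of dimension $d$.
\end{definition}

The condition on $a_B$ says that the crepant quotient pair on $Y/G$ is $\eps$-lc. It is inherited by subgroups of $G$.

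\begin{theorem}\label{triples}
For all $d\ge2$ we have $g_d(\eps)\le(18+o(1))\,\eps^{-2^{d-1}}$ as $\eps\to0$. Moreover, $g_2(\eps)\le18\,\eps^{-2}$ for all sufficiently small $\eps$.
\end{theorem}

If $X=Y/G$ is as in the introduction and $\eps<1$, we obtain an $\eps$-triple by pulling back a general element of $\frac1k|-kK_X|$, with $k$ large and divisible. So $M_d(\eps)\le g_d(\eps)$, and Theorem~\ref{main} follows from Theorem~\ref{triples} and Proposition~\ref{example}. The same argument bounds the orbifold fundamental group of an $\eps$-lc log Fano pair with standard coefficients.

\subsection{Results used in the proof}
We rely on the following theorems.
\begin{enumerate}[label=(\Alph*),ref=\Alph*]
\item\label{bab} \cite[Theorem~1.1]{Bir21}. For fixed $m$ and $\eps_0>0$, the $\eps_0$-lc Fano varieties $W$ of dimension $m$ are bounded. In particular, a fixed multiple of $-K_W$ is very ample of bounded degree.
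\item\label{compl} \cite[Theorem~1.8]{Bir19}. There is $\nu=\nu(d)$ with the following property. Let $W\to Z$ be a contraction with $\dim W=d$ and $\dim Z>0$, where $W$ is of Fano type over $Z$. Let $(W,S)$ be lc, with $S$ reduced and $-(K_W+S)$ nef over $Z$. Then, over a neighbourhood of any point of $Z$, there is $\Delta^+\ge S$ with $(W,\Delta^+)$ lc and $\nu(K_W+\Delta^+)\sim0$.
\item\label{jordan} \cite{PS16,Bir21,Zha06}. A finite group of automorphisms of a $d$-dimensional variety of Fano type has an abelian subgroup of index at most $J=J(d)$.
\item\label{toroidal} \cite[Theorem~1.1]{ADK13}. A dominant morphism of varieties $U\to S$ is birational to a toroidal morphism $\cW\to S'$ of smooth projective varieties with simple normal crossing boundaries, such that $\cW\setminus\partial\cW$ is an open subset of $U$.
\item\label{ambro} \cite[Theorem~3.3]{Amb05}. Let $(X,B)$ be a projective klt pair with $K_X+B\sim_\Q0$, and let $X\to T$ be a contraction. On every sufficiently high resolution $T'$ of $T$ we have $K_{T'}+D+M\sim_\Q0$, where $M$ is the pullback of a nef and big $\Q$-divisor, and $D$ has coefficient $1-\inf\{a_B(v)\mid v|_{\C(T)}=\ord_P\}$ along each prime divisor $P$.
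\item\label{hjl} \cite{HJL22}. Let $Y\to Z$ be a contraction of relative dimension one, with $Y$ canonical, $-K_Y$ relatively ample and $K_Z$ $\Q$-Cartier. Then $Z$ is $\frac12$-lc.
\item\label{popa} \cite[Variant~1.6]{PoS14}. Let $f\colon E\to W$ be a contraction of normal projective varieties of relative dimension one, with $\dim W=m$, and let $A$ be very ample on $W$. Let $\Gamma\ge0$ have horizontal coefficients at most one, with $K_E+\Gamma$ $\Q$-Cartier. For $k$ sufficiently divisible, every section of $k(K_E+\Gamma+(m+1)f^*A)$ on a general fibre extends to $E$. (Apply the cited result on a log resolution, to the strict transform of the horizontal part of $\Gamma$.)
\item\label{ehrhart} \cite{Ehr55}. A planar convex body whose centroid is its only interior lattice point has area at most $9/2$ times the covolume of the lattice.
\end{enumerate}

\subsection{A remark on exact values}
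Our error terms depend on the constants in \eqref{bab}--\eqref{toroidal}, and we do not make them explicit. Taking $k=u$ and the linear action of $S_3$ in the proof of Proposition~\ref{example} gives log Fano pairs, and hence $1/q$-triples, with groups of order $18u_{d-1}^2$. This also works when $d=2$. It would be interesting to know whether $g_d(1/q)=18u_{d-1}^2$ for large $q$. We also leave open the leading constant of $M_2(\eps)$.

\section{Proof of Theorem~\ref{triples}}\label{sec:proof}
Let $(Y,B,G)$ be an $\eps$-triple of dimension $d$, and let $f\colon Y\to Z$ be an equivariant contraction whose generic fibre $F$ has dimension $r\ge1$. Put $\KK:=\C(Z)$ and $\LL:=\C(Y)$, and let $G_F$ be the kernel of the action of $G$ on $Z$. When $\dim Z>0$ define
\[
\delta:=\inf\{a_B(v)\mid v\text{ is nontrivial and integer-valued on }\KK^G\}.
\]

\begin{lemma}\label{base}
For every $0<\delta'<\delta$ there is a $\delta'$-triple $(Z,B_Z,G/G_F)$.
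\end{lemma}

\begin{proof}
Every prime divisor $Q\subset Z$ is dominated by a prime divisor of $Y$. Since $B\ge0$, some extension $v$ of $\ord_Q$ has $a_B(v)\le1$. In particular $\delta\le1$.

Apply~\eqref{ambro} to $Y/G\to T:=Z/G$, choosing $T'$ so that $D$ has simple normal crossings. The coefficients of $D$ are at most $1-\delta$. By Kodaira's lemma, $M$ is $\Q$-linearly equivalent to a semiample divisor plus an arbitrarily small multiple of a fixed effective divisor. So we can choose $M\ge0$ such that $(T',D+M)$ has log discrepancies at least $\delta'$. Push $D+M$ forward to $T$, and let $B_Z$ be the crepant pullback to $Z$. By the first paragraph $a_{B_Z}(\ord_Q)\le1$ for all $Q$, so $B_Z\ge0$.
\end{proof}

We call $f$ \emph{$V$-bounded} if $F$ carries a $G$-invariant $\Q$-Cartier Weil divisor $H$ such that $\vol(H)\le V$ and $|H|$ defines a generically finite map. The next result replaces the product--sum inequalities, and like them it comes from Minkowski's theorem. It shows that a large group on the fibre forces milder singularities on the base.

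\begin{proposition}\label{key}
There is $c=c(d,V)>0$ such that, if $f$ is $V$-bounded, then:
\begin{enumerate}
\item $|G_F|\le c^{-1}\eps^{-r}$;
\item if $\dim Z>0$ then $\delta\ge c\,\eps^{r+1}|G_F|$.
\end{enumerate}
\end{proposition}

For toric Mori fibre spaces, the use of Diophantine approximation to bound the singularities of the base is due to Alexeev and Borisov~\cite{AB14}. Birkar~\cite{Bir23} introduced the reduction of such questions to toric ones by means of complements and toroidalisation.

We need some preparation. Let $R_k:=H^0(F,kH)\subset\LL$. A function has \emph{height at most $k$} if it is a ratio of two elements of $R_k$. If $x=(x_1,\ldots,x_r)$ is a transcendence basis of $\LL/\KK$ with heights at most $k_1,\ldots,k_r$, then
\begin{equation}\label{bezout}
[\LL:\KK(x)]\le k_1\cdots k_rV.
\end{equation}
Indeed, the left side is the intersection number of the moving parts of the $r$ pencils on a resolution. After scaling, each of these is dominated by the moving part of $|k_1\cdots k_rH|$.

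Fix a valuation $w$ of $\KK$, and let $\mathcal E$ be the set of valuations of $\LL$ restricting to $w$. Let $z_1,\ldots,z_{d-r}\in\KK$ consist of a uniformiser and lifts of a transcendence basis of the residue field. (If $Z$ is a point there is no $w$, and there are no $z_i$.) Put
\[
\omega_x:=\dlog z_1\wedge\cdots\wedge\dlog z_{d-r}\wedge\dlog x_1\wedge\cdots\wedge\dlog x_r .
\]
We say that $v$ is \emph{monomial in $x$} if $v(\sum c_\mu x^\mu)=\min v(c_\mu x^\mu)$ for all $c_\mu\in\KK$. Suppose that $v|_\KK$ is a nonnegative multiple of $w$. By~\S\ref{subsec:disc}, $a_{\omega_x}(v)\ge0$, with equality if and only if $v$ is monomial in $x$.

\begin{lemma}\label{degree}
Let the $x_i$ have height at most $k$, and let $\Omega$ be an $\ell$-canonical form without zeros in codimension one on $F$. Then $\varphi:=\Omega/\omega_x^\ell$ has height at most $2rk\ell$. The irreducible relation $\Phi(\varphi,x)=0$ over $\KK$ has degree at most $k^rV$ in $\varphi$, and at most $2r\ell k^rV$ in each $x_j$.
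\end{lemma}

\begin{proof}
Write $x_i=P_i/Q_i$ with $P_i,Q_i\in R_k$, and let $s:=\prod(P_iQ_i)^\ell\in R_{2rk\ell}$. On $F$ the form $\omega_x$ has at most simple poles, all along zeros of the sections $P_i,Q_i$. Hence $s/\varphi\in R_{2rk\ell}$. The degree bounds follow from~\eqref{bezout}, applied to $x$ and, whenever $\Phi$ involves $x_j$, to the basis obtained by replacing $x_j$ with $\varphi$.
\end{proof}

\begin{lemma}\label{minimiser}
Suppose that $w$ is $G$-invariant. There are a $G$-invariant $v\in\mathcal E$ and a $\nu(d)$-canonical form $\Omega$, without zeros in codimension one on $F$, such that $v$ minimises both $a_B$ and $a_\Omega$ on $\mathcal E$.
\end{lemma}

\begin{proof}
After scaling, $w=\ord_D$ for a prime divisor $D$ on a smooth affine $G$-variety $Z^\circ$ with a birational morphism to $Z$. We shrink $Z^\circ$ around the generic point of $D$ when necessary. Choose a $G$-invariant $\Gamma\ge0$ with $(Y,\Gamma)$ klt and $-(K_Y+\Gamma)$ ample. Normalise the main component of $Y\times_ZZ^\circ$, and take an equivariant log resolution $W$ of $B$, $\Gamma$ and the fibre over $D$, by blowing up centres of codimension at least two. Let $h\colon W\to Z^\circ$ be the induced morphism and write $h^*D=\sum m_iS_i$. We may assume that every $S_i$ dominates $D$ and, after blowing up strata, that distinct $S_i$ in the same $G$-orbit are disjoint.

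Let $\Delta_0$ be the crepant pullback of $B$. Add a small invariant exceptional divisor to the crepant pullback of $\Gamma$ to obtain $\Delta_1$ with $-(K_W+\Delta_1)$ ample over $Z^\circ$. Put $\Delta_s:=(1-s)\Delta_0+s\Delta_1$. We may assume that its only vertical components are among the $S_i$. Its horizontal coefficients are less than one, and are nonnegative on divisors not exceptional over $F$. The minimum over $\mathcal E$ of the log discrepancy of $(W,\Delta_s)$ is therefore
\[
\lambda_s=\min_i\,(1-\operatorname{coeff}_{S_i}\Delta_s)/m_i .
\]
Perturb the vertical coefficients of $\Delta_1$ invariantly, so that for $s=1$ these ratios differ on different orbits. For a small rational $s>0$ the minimum $\lambda_s$ is attained on a single orbit, which also attains $\lambda_0$. Let $S$ be the sum of the divisors in this orbit, and put $\Delta:=\Delta_s+\lambda_sh^*D$. Then $\Delta$ has coefficient one along $S$ and coefficients less than one elsewhere, and $A:=-(K_W+\Delta)$ is ample over $Z^\circ$.

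Let $R$ be the union of the horizontal exceptional divisors and the $S_i\not\subset S$. It contains the negative part of $\Delta$, and
\begin{equation}\label{rigid}
h_*\cO_W(E)=\cO_{Z^\circ}\quad\text{for every effective divisor $E$ supported on $R$.}
\end{equation}
Write $-\lfloor\Delta\rfloor=E_0-S$, so that $E_0$ is such a divisor. By Kawamata--Viehweg vanishing, $\cO_{Z^\circ}=h_*\cO_W(E_0)$ surjects onto $h_*\cO_S(E_0)$. At the generic point of $D$ the target has a nonzero direct summand for each component of $S$. A cyclic module over a local ring is indecomposable, so $S$ is irreducible. Hence the multiple $v\in\mathcal E$ of $\ord_S$ is $G$-invariant and minimises $a_B$.

Choose $E\ge0$ with support exactly $R$ such that $\Delta+E-S$ has coefficients in $[0,1)$, and choose a general effective $A_0\sim_\Q A$. The pair $(W,\Delta+E+A_0)$ is plt, and its log canonical divisor is $\Q$-linearly equivalent to $E$. By~\cite{BCHM10} it has a good minimal model $W'$ over $Z^\circ$. By~\eqref{rigid} the contracted divisors are exactly the components of $R$. So the generic fibre of $W'$ is isomorphic to $F$ in codimension one, and the transform $S'$ of $S$ supports the whole fibre over $D$. In particular $S'\sim_\Q0$ over $Z^\circ$, and $W'$ is of Fano type over $Z^\circ$.

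Run a $-(K_{W'}+S')$-MMP over $Z^\circ$. It does not contract $S'$, and it is crepant for the transform of $\Delta+E+A_0$. Its outcome therefore satisfies the hypotheses of~\eqref{compl}. By the negativity lemma, the resulting complement pulls back to a divisor $\Delta^+\ge S'$ on $W'$ with $(W',\Delta^+)$ lc and $\nu(K_{W'}+\Delta^+)\sim0$, near the generic point of $D$. Take $\Omega$ with divisor $-\nu\Delta^+$ there. Then $a_\Omega\ge0$ on $\mathcal E$, and $a_\Omega(v)=0$.
\end{proof}

\begin{lemma}\label{monomial}
There is $k=k(d,V)$ such that the valuation $v$ of Lemma~\ref{minimiser} is monomial in a transcendence basis of $\LL/\KK$ whose elements have height at most $k$.
\end{lemma}

\begin{proof}
Choose a transcendence basis $y=(y_1,\ldots,y_r)$ of height at most one, and put $y_0:=\Omega/\omega_y^\nu$ and $\LL_0:=\KK(y_0,\ldots,y_r)$. By Lemma~\ref{degree}, the height of $y_0$ and the degree of the relation $\Phi(y_0,\ldots,y_r)=0$ are bounded. The polynomial $\Phi$ involves $y_0$ and is not a multiple of $y_0$. It is absolutely irreducible, because $\KK$ is algebraically closed in $\LL$. The polynomials of bounded degree with these properties form a constructible set $\mathcal P$ over $\C$, depending only on $d$ and $V$.

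For a smooth locally closed subvariety $S\subset\mathcal P$, let $U\subset S\times\mathbb A^{r+1}$ be the open part of the universal hypersurface where $y_0\cdots y_r\,\partial\Phi/\partial y_0\ne0$. Then $U\to S$ is smooth with irreducible fibres, and the relative form $y_0(\dlog y_1\wedge\cdots\wedge\dlog y_r)^\nu$ vanishes nowhere. Apply~\eqref{toroidal}. Cover $\cW$ by finitely many affine open sets $\cV$, on each of which the relative logarithmic differentials have a basis $\dlog g_1,\ldots,\dlog g_r$ with the $g_i$ invertible on $\cV\setminus\partial\cW$. The set $\cW\setminus\partial\cW$ meets all fibres over a dense open subset of $S$. By noetherian induction, finitely many of these open subsets cover $\mathcal P$.

Our polynomial $\Phi$ is a $\KK$-point of one of them, and $(\Phi,y_0,\ldots,y_r)$ is an $\LL_0$-point of the corresponding $\cW\setminus\partial\cW$. Since $\cW$ is proper, there is a chart $\cV$ such that $\cO(\cV)$ maps into the valuation ring of $v$. The functions $g_i$ of this chart give a transcendence basis $g$ of $\LL_0/\KK$. They have bounded height, as they come from a finite list of rational expressions in $y_0,\ldots,y_r$ and the coefficients of $\Phi$. We claim that $v$ is monomial in $g$.

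The commuting derivations $\theta_i=g_i\,\partial/\partial g_i$ are logarithmic vector fields on $\cV$, so they preserve $\cO(\cV)$. The function $\varphi:=\Omega/\omega_g^\nu$ comes from a unit on $\cV\setminus\partial\cW$, so $\theta^\alpha\varphi\in\varphi\,\cO(\cV)$ for every multi-index $\alpha$. For $\psi\in\LL_0$ set
\[
v'(\psi):=\inf_\alpha v(\theta^\alpha\psi).
\]
The $\psi$ with $v'(\psi)>-\infty$ form a ring containing $\KK$, $\varphi$, the $g_i$ and the image of $\cO(\cV)$. Its fraction field is $\LL_0$. The Taylor expansion $\psi\mapsto\sum_\alpha\theta^\alpha\psi\,s^\alpha/\alpha!$ is a ring homomorphism, so by Gauss's lemma $v'$ is multiplicative on this ring, and it extends to $\LL_0$. It restricts to $w$ on $\KK$, and $v'(\varphi)=v(\varphi)$.

Each term of a polynomial $\psi\in\KK[g]$ is a $\Q$-linear combination of the $\theta^\alpha\psi$. Hence $v'$ is monomial in $g$, with rational weights, and any extension of $v'$ to $\LL$ belongs to $\mathcal E$. The minimality of $v$ now gives
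\[
v(\varphi)/\nu+a_{\omega_g}(v)=a_\Omega(v)\le a_\Omega(v')=v(\varphi)/\nu .
\]
So $a_{\omega_g}(v)=0$, which proves the claim.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{key}]
Passing to a subgroup of index at most $J$ changes $|G_F|$ and $\delta$ by factors of at most $J$. By~\eqref{jordan} we may therefore assume that $G$ is abelian.

Suppose that $\dim Z>0$, and let $w$ be any valuation of $\KK$ that is integer-valued on $\KK^G$. Replace $G$ by the stabiliser of $w$. This does not change $G_F$, and $w$ remains integer-valued on the fixed field. Let $v$ be as in Lemma~\ref{minimiser}. For (ii) it suffices to bound $a_B(v)$ from below. Since $v$ is invariant, the initial form of any element of $R_k$ is a sum of initial forms of $G$-eigenvectors in $R_k$. So, by Lemma~\ref{monomial}, $v$ is monomial in a transcendence basis $x$ consisting of ratios of such eigenvectors. If $Z$ is a point, take any transcendence basis $x$ of this kind, and use only $t=0$ below.

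Put $e:=k^rV$. Let $M\subset\Z^r$ be the lattice of those $\mu$ for which $x^\mu$ is $G_F$-invariant, and let $\Lambda\supset\Z^r$ be its dual. By~\eqref{bezout} at most $e$ elements of $G_F$ act trivially on $\KK(x)$. Hence the covolume of $\Lambda$ satisfies
\[
\kappa:=[\Z^r:M]^{-1}\le e/|G_F| .
\]
Let $\mu_1,\ldots,\mu_r$ be a basis of $M$. Every character of $G/G_F$ occurs in $\KK$, so there are $c_j\in\KK^*$ such that $y_j:=c_jx^{\mu_j}$ is $G$-invariant. Comparing degrees gives $[\LL^G:\KK^G(y)]\le e$. Define $\gamma\in\Q^r$ by $\langle\mu_j,\gamma\rangle=w(c_j)$.

For nonzero $(t,\rho)\in\Q_{\ge0}\times\Q^r$, let $v_{t,\rho}$ be the valuation of $\KK(x)$ that restricts to $tw$ and is monomial in $x$ with weights $\rho$. Let $b(t,\rho)$ be the least value of $a_B$ on its extensions to $\LL$, and put $b(0,0):=0$. If $t\in\Z$ and $\rho+t\gamma\in\Lambda$, then $v_{t,\rho}$ is integer-valued on $\KK^G(y)$. Each extension then becomes integer-valued on $\LL^G$ after multiplication by a positive integer at most $e$. Thus
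\begin{equation}\label{lower}
b(t,\rho)\ge\eps/e\qquad\text{for all nonzero $(t,\rho)$ with $t\in\Z_{\ge0}$ and $\rho+t\gamma\in\Lambda$.}
\end{equation}

Next write $a_B=a_{\varphi\omega_x^\ell}$, and let $\sum_{i=0}^np_i(x)\varphi^{n-i}=0$ be the irreducible relation. On extensions of $v_{t,\rho}$, the value of $a_B$ is the value of $\varphi$ divided by $\ell$. As in~\cite{BDY26}, the least such value can be read off from the Newton polygon:
\[
b(t,\rho)=\min_{i\ge1,\ p_i\ne0}\frac{v_{t,\rho}(p_i)-v_{t,\rho}(p_0)}{i\ell}.
\]
By Lemma~\ref{degree} the $p_i$ have degree at most $2r\ell e$ in each variable. So, with $C:=4r^2e$,
\begin{equation}\label{lipschitz}
|b(t,\rho)-b(t,\rho')|\le C\|\rho-\rho'\|_\infty .
\end{equation}

By Minkowski's theorem there is a nonzero $\rho\in\Lambda$ with $\|\rho\|_\infty\le\kappa^{1/r}$. Then \eqref{lower} and~\eqref{lipschitz} give $\eps/e\le C\kappa^{1/r}$, which proves (i).

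For (ii) put $\xi:=(v(x_1),\ldots,v(x_r))$ and $\sigma:=\eps/(2Ce)$. The lattice of all $(t,\rho)$ with $t\in\Z$ and $\rho+t\gamma\in\Lambda$ has covolume $\kappa$. By Minkowski's theorem it contains a nonzero point with $0\le t\le\kappa\sigma^{-r}$ and $\|\rho-t\xi\|_\infty\le\sigma$. Since $v$ extends $v_{1,\xi}$,
\[
\frac\eps e\le b(t,\rho)\le t\,b(1,\xi)+C\sigma\le\kappa\sigma^{-r}a_B(v)+\frac{\eps}{2e}.
\]
Hence $a_B(v)\ge\eps\sigma^r|G_F|/(2e^2)$, as required.
\end{proof}

We can now find the exponent. Given an $\eps$-triple, take an equivariant resolution of $Y$ and run the equivariant MMP over $Y$. By the negativity lemma, the crepant pullbacks of $B$ and of a log Fano boundary to the resulting terminal model are effective. So we again have an $\eps$-triple. After a further equivariant MMP, we may assume that
\begin{equation}\label{mfs}
\text{$Y$ is terminal and $f\colon Y\to Z$ is a $G$-Mori fibre space.}
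\end{equation}
By~\eqref{bab}, such an $f$ is $V$-bounded for some $V=V(d)$.

The classification of the finite subgroups of $\mathrm{PGL}_2(\C)$ gives $g_1(\eps)\le2/\eps+60$. Assume that $g_j(\eps)=O(\eps^{-2^{j-1}})$ for $j<d$, and let $f$ be any $V$-bounded contraction. If $r=d$ then $|G|=O(\eps^{-d})$. If $r<d$ then Lemma~\ref{base} and Proposition~\ref{key} give
\[
|G|=|G_F|\cdot O\Bigl(\bigl(\eps^{r+1}|G_F|\bigr)^{-2^{d-r-1}}\Bigr)=O\bigl(\eps^{-(r+1)2^{d-r-1}}\bigr).
\]
Since $r+1\le2^r$, it follows by induction that $g_d(\eps)=O(\eps^{-2^{d-1}})$ for all $d$. We also see that
\begin{equation}\label{small}
|G|\le C(d,V)\,\eps^{-\frac34\cdot2^{d-1}}\qquad\text{if $f$ is $V$-bounded, $r\ge2$ and $d\ge3$.}
\end{equation}

To find the leading constant we must look more closely at the case $r=1$, $d\ge2$. The geometric generic fibre is then $\P^1$, and $B$ has degree two on it. Let $\alpha$ be the smallest log discrepancy of a point of this fibre. Estimates of order $\eps^2$ in relative dimension one are known~\cite{Che22}. We need the fact that the constant improves to one as $\alpha\to0$. The description of valuations by discs used below also underlies the root formula in~\cite{Jia26,BDY26}.

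\begin{lemma}\label{heavy}
If $r=1$ and $\alpha\le1/16$, then $\delta\ge(1-2\alpha)\,\eps^2|G_F|$.
\end{lemma}

\begin{proof}
At most two geometric points have log discrepancy $\alpha$. Suppose first that there is only one. It is $\KK$-rational and fixed by $G$, and its complement is an affine line. The barycentre of an orbit of $\KK$-points is a second fixed point. Choose a coordinate $x$ that puts these points at $\infty$ and $0$, respectively. Then $G_F$ is cyclic, say of order $g$. By Hilbert's Theorem~90, $\LL^G=\KK^G(y)$ for some $y\in\KK^*x^g$.

On the $y$-line the quotient pair has log discrepancy $\alpha/g$ at $\infty$, and at most $1/g$ at $0$. Its finite geometric points $y_j$ carry coefficients $b_j<1$, of total mass $1+\alpha/g<2$. Let $w$ be an integer-valued valuation of $\KK^G$, extended to an algebraic closure. Every valuation of $\KK^G(y)$ extending $w$ is given by a disc $\{w(y-c)\ge\rho\}$, meaning that it is induced by the valuation monomial in $y-c$ with weight $\rho\in\Q$. Up to an additive constant, its log discrepancy is
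\[
\rho-\sum_jb_j\min\{\rho,w(c-y_j)\}.
\]
The slope in $\rho$ is one minus the mass of the disc. The discs of mass greater than one are nested, so the minimum $\delta_w$ of $a_B$ is attained at the smallest of them, say $\{w(y-c)\ge\xi\}$.

This disc is stable under the decomposition group of $w$. It contains the barycentre of the $y_j$ that lie in it, which belongs to the henselisation of $\KK^G$. Since $\KK^G$ is dense in its henselisation, we can take $c\in\KK^G$. If $g\ge2$, the nonzero $y_j$ have mass less than one, so we can take $c=0$. In both cases the slopes lie between $-\alpha/g$ and $1/g$.

For nonzero $(t,p)\in\Z_{\ge0}\times\Z$, the valuation that restricts to $tw$ and is monomial in $y-c$ with weight $p$ is integer-valued on $\LL^G$. Writing $s:=p-t\xi$, we obtain
\begin{equation}\label{triangle}
\eps\le t\delta_w+\max\{s,-\alpha s\}/g .
\end{equation}
By Minkowski's theorem on linear forms, we can choose $(t,p)$ with $t\le1/(\eps g)$ and $|s+g\delta_wt|<\eps g$. Then $t\delta_w+s/g<\eps$, so~\eqref{triangle} forces
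\[
\eps\le t\delta_w-\alpha s/g<(1+\alpha)t\delta_w+\alpha\eps .
\]
Hence $\delta_w\ge\frac{1-\alpha}{1+\alpha}\eps^2g$, which proves the lemma in this case.

Now suppose that there are two such points. Let $\KK'/\KK$ be the extension of degree at most two over which they are defined. Then $\LL\KK'$ is Galois over $\LL^G$, and a subgroup of index at most two fixes both points. Repeat the argument for this subgroup, placing the points at $0$ and $\infty$. Now $g\ge|G_F|/2$, we can take $c=0$, and~\eqref{triangle} improves to $\eps\le t\delta_w+\alpha|s|/g$. Choosing $|s|\le\eps g/(2\alpha)$ and $t\le2\alpha/(\eps g)$ gives $\delta_w\ge\eps^2g/(4\alpha)$. Returning to $\KK^G$ costs a factor of at most two. So $\delta\ge\eps^2|G_F|/(16\alpha)\ge\eps^2|G_F|$.
\end{proof}

When $\alpha$ stays away from zero, we merge $f$ with the next fibration. The passage to a bounded base is the one used for volumes in~\cite{BDY26}.

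\begin{lemma}\label{light}
Assume~\eqref{mfs}, with $d\ge3$, $r=1$ and $\alpha\ge\eta$, where $1/\eta$ is a positive integer. Then there is an $\eps$-triple $(Y',B',G)$ with a $V$-bounded contraction of relative dimension at least two, where $V=V(d,\eta)$.
\end{lemma}

\begin{proof}
The base of a $G$-Mori fibre space is $G\Q$-factorial, so $Z$ is $\frac12$-lc by~\eqref{hjl}. An equivariant MMP gives a birational contraction $Z\dashrightarrow Z'$ and a $G$-Mori fibre space $Z'\to Z''$. Its general fibre $W$ is a $\frac12$-lc Fano variety, of dimension $m\ge1$ say. By~\eqref{bab}, a fixed multiple $A$ of $-K_W$ is very ample, and $A^m$ is bounded. Since $Y$ is of Fano type, we can run an equivariant MMP for the pullback of an invariant ample divisor on $Z'$. This gives an $\eps$-triple $(Y',B',G)$ with a contraction $Y'\to Z'$.

Let $E$ be a very general fibre of $Y'\to Z''$, with boundary $B_E\sim_\Q-K_E$. It has dimension $m+1\ge2$, and it is fibred in rational curves over $W$. The horizontal coefficients of $B_E$ are at most $1-\eta$. We also write $A$ for its pullback to $E$, and put
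\[
\lambda:=(m+1)/\eta+1,\qquad M:=-K_E+\lambda A,\qquad H:=K_E+(m+3)M .
\]
Canonical divisors can be chosen invariant, so $H$ corresponds to an invariant divisor on the generic fibre of $Y'\to Z''$.

Apply~\eqref{popa} with $\Gamma=(1+\eta)B_E$. For $k$ sufficiently divisible, $|k(M-A)|$ restricts to the complete system of degree $2k$ on a general fibre of $E\to W$. Since $kA$ separates $k$-jets on $W$, the divisor $kM$ separates $k$-jets at a general point of $E$. By Nadel vanishing on a resolution (see~\cite[\S6]{ELMNP09}), $H$ separates $1$-jets at a general point. So $|H|$ defines a generically finite map.

As $\vol(H)\le(m+3)^{m+1}\vol(M)$, it remains to bound $\vol(M)$. Let $E_p$ be the fibre over a general point $p\in W$, and let $0\le D\sim_\Q M$ have multiplicity $\mu$ along $E_p$. Let $C$ be a general complete intersection curve of members of $|A|$ through $p$, and let $S\subset E$ be its preimage, a normal surface. The divisor
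\[
\Gamma:=(1-\tfrac\eta2)B_E|_S+\tfrac\eta2(D|_S-\mu E_p)
\]
is effective, and its horizontal coefficients are at most $(1-\frac\eta2)(1-\eta)+\eta\le1$. By adjunction,
\[
K_S+\Gamma+2A\sim_\Q(m+1+\tfrac{\eta\lambda}2)A-\tfrac{\eta\mu}2E_p .
\]
By~\eqref{popa} for $S\to C$, a multiple of this divisor has a nonzero section. Hence $\mu\le\mu_0:=3\lambda A^m$. The curve $E_p$ has trivial normal bundle and $M\cdot E_p=2$. Therefore $h^0(kM)\le(2k+1)\binom{k\mu_0+m}{m}$, and $\vol(M)\le2(m+1)\mu_0^m$.
\end{proof}

The constant $18$ arises in dimension two. As in the equality case of~\cite{AKLN21}, the decisive estimate is Ehrhart's.

\begin{lemma}\label{surface}
For all sufficiently small $\eps$ we have $g_2(\eps)\le18\,\eps^{-2}$.
\end{lemma}

\begin{proof}
Assume~\eqref{mfs}, so that $Y$ is a smooth rational surface. If $r=1$ and $\alpha\le1/16$, then Lemma~\ref{base}, Lemma~\ref{heavy} and Proposition~\ref{key}(i) give
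\[
|G|\le|G_F|\,g_1\bigl(\tfrac23\eps^2|G_F|\bigr)\le3\eps^{-2}+O(\eps^{-1}).
\]

In the remaining cases we first bound $Y$. If $Y$ is del Pezzo, put $H:=-K_Y$. Otherwise $r=1$ and $\alpha>1/16$. Let $C$ be a horizontal curve, with coefficient $b\le1-\alpha$ in $B$. Then $(K_Y+bC)\cdot C\le0$ and $(K_Y+C)\cdot C\ge-2$. Hence $C^2\ge-32$ and $K_Y\cdot C\le32$. So $H:=-K_Y-17f^*K_Z$ is positive on all curves. It is also $\Q$-effective, hence ample, and $H^2\le144$. In both cases Reider's theorem shows that $K_Y+4H$ gives an equivariant nondegenerate embedding $Y\subset\P^n$, with $n$ and the degree bounded.

By Jordan's theorem, $G\subset\mathrm{GL}_{n+1}(\C)$ has a normal abelian subgroup $G'$ of bounded index. Choose coordinates in which $G'$ is diagonal. The stabiliser of $Y$ in the diagonal torus of $\mathrm{PGL}_{n+1}(\C)$ is that of its Chow form, so there are only finitely many possibilities for it. Its identity component $T$ has dimension at most two, and $G'\cap T$ has bounded index in $G$.

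Let $T_1\subset T$ be a one-dimensional subtorus with bounded weights. It fixes pointwise a divisor over $Y$ of bounded log discrepancy, namely its sink or the exceptional curve of a weighted blowup of its sink. The group $G\cap T_1$ lies in the inertia group of this divisor, so $|G\cap T_1|=O(\eps^{-1})$. It follows that $|G|=O(\eps^{-1})$ if $\dim T\le1$. The same holds if $\dim T=2$ and two coordinates have the same $G'$-character, since $G'\cap T$ then lies in the kernel of a bounded nontrivial character of $T$.

So we may assume that $Y$ is toric with torus $T$, and that the eigenspaces of $G'$ are the coordinate lines. Then $G$ permutes these lines and normalises $T$. Let $N_Y$ be the lattice of one-parameter subgroups, and write $G\cap T=N/N_Y$. The group $\bar G:=G/(G\cap T)$ acts faithfully on $N_Y$, preserving the fan. We normalise area so that $N_Y$ has covolume one.

Since $B|_T$ is a multiple of the divisor of a Laurent polynomial, the restriction of $a_B$ to toric valuations is a convex homogeneous function. It is at most one on the primitive ray generators in $N_Y$, and at least $\eps$ on $N\setminus\{0\}$. So, if $P$ is the convex hull of the ray generators, the interior of $\eps P$ contains no nonzero point of $N$.

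If $Y=\P^2$ then $P$ has area $3/2$ and centroid $0$. By~\eqref{ehrhart} we have $|G\cap T|\le3\eps^{-2}$. As $|\bar G|\le6$, this gives $|G|\le18\eps^{-2}$.

Otherwise there are ray generators $n_1,-n_1,n_2$ such that $n_1,n_2$ is a basis of $N_Y$. By symmetry, the interior of $\eps\conv\{\pm n_1,\pm n_2\}$ contains no nonzero point of $N$. Minkowski's theorem gives $|G\cap T|\le2\eps^{-2}$, so $|G|\le16\eps^{-2}$ if $|\bar G|\le8$. The only remaining possibility is that $\bar G$ is dihedral of order $12$. Then $P$ contains a centrally symmetric hexagon of area at least $3$. Hence $|G\cap T|\le\frac43\eps^{-2}$, and again $|G|\le16\eps^{-2}$.
\end{proof}

Finally, let $d\ge3$, and assume Theorem~\ref{triples} in dimension $d-1$. Fix $\eta\le1/16$ with $1/\eta\in\Z_{>0}$, and consider an $\eps$-triple satisfying~\eqref{mfs}. If $r\ge2$, or if $r=1$ and $\alpha\ge\eta$, then $|G|=o(\eps^{-2^{d-1}})$ by~\eqref{small} and Lemma~\ref{light}. Otherwise, by Lemmas~\ref{base} and~\ref{heavy}, the base carries a $\delta'$-triple with
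\[
\delta'=(1-3\eta)\,\eps^2|G_F| .
\]
Proposition~\ref{key}(i) shows that $\delta'=O(\eps)$, so $\delta'\to0$ uniformly as $\eps\to0$. By induction,
\[
|G|\le|G_F|\,(18+o(1))\,(\delta')^{-2^{d-2}}\le(18+o(1))\,(1-3\eta)^{-2^{d-2}}\,\eps^{-2^{d-1}} .
\]
Letting first $\eps$ and then $\eta$ tend to zero proves Theorem~\ref{triples}, and with it Theorem~\ref{main}.\qed

\end{document}
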